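\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\oX}{\overline X}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title[Fundamental groups and the log canonical class]{Fundamental groups and the logarithmic canonical class:\\ a sharp inequality for arbitrary groups}
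\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\oX\setminus D$ be a smooth quasi-projective $n$-fold with $K_{\oX}+D$ pseudo-effective, and let $\Gamma$ be any quotient of $\pi_1(X)$. We prove that, up to an arbitrarily small ample class, $\frac{\pi n}{n+1}(K_{\oX}+D)$ contains a positive current dominating the energy of an equivariant map to the unit sphere of $\ell^2(\Gamma)$. The group need not be linear or residually finite, and the constant is optimal in every dimension. We deduce a sharp bound for the bottom of the spectrum of the covering, valid in the projective case for every K\"ahler metric and expressed by its total scalar curvature. We also deduce a Milnor--Wood inequality whose constant depends neither on the group nor on the dimension, and volume bounds for subvarieties. The degeneracy of entire curves for non-linear groups is not obtained here.
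\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hyperbolicity and fundamental groups}
A variety with a complicated fundamental group is expected to be negatively curved, in two senses: its logarithmic canonical class should be positive, and its entire curves should be algebraically degenerate. For linear groups both expectations are theorems. Building on \cite{Zuo96,Yam10,CCE15}, Cadorel, Deng and Yamanoi \cite[Theorem A]{CDY} proved that a quasi-projective variety with a big and Zariski dense representation into a semisimple algebraic group is strongly of log general type and pseudo Picard hyperbolic. Their proof uses harmonic maps to buildings and variations of Hodge structure, so it needs a finite-dimensional representation.

For arbitrary groups, the qualitative side of the first expectation has moved recently. OpenAI \cite{OAI} announced that special compact K\"ahler manifolds have virtually abelian fundamental group, and Jiang--Li \cite{JL} announced the nilpotent analogue for open manifolds. These statements do not say \emph{how} positive the group forces the canonical class to be. We answer this question for every group, with the best constant.

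We fall short of the full non-linear analogue of \cite[Theorem A]{CDY}: nothing is proved below about entire curves. For surfaces of log general type their degeneracy has been announced in \cite{GHX}. In higher dimension, to our knowledge, it is open for general non-linear groups.

Let $\oX$ be a smooth projective variety of dimension $n$, let $D$ be a simple normal crossing divisor, possibly empty, and put $X=\oX\setminus D$. Let $p:Y\to X$ be a connected Galois covering with group $\Gamma$. We measure the non-amenability of $\Gamma$ as follows.

\begin{dfn}\label{def:energy}
Let $U\subset X$ be open. A \emph{$\Gamma$-partition of unity} over $U$ is a function $\rho\ge0$ on $p^{-1}(U)$ such that $\sum_{\gamma}\rho(\gamma y)=1$ and the map $y\mapsto(\rho(\gamma^{-1}y))_\gamma\in\ell^1(\Gamma)$ is smooth. Its \emph{energy form} is the semipositive $(1,1)$-form on $U$ given by
\[
e(\rho)=\sum_{\gamma\in\Gamma}\gamma^*\Big(\frac{i\,\partial\rho\wedge\db\rho}{2\rho}\Big),
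\]
where the quotient is set equal to $0$ at the zeros of $\rho$.
\end{dfn}

On a curve, $e(\rho)$ is the Dirichlet energy density of the equivariant map to the unit sphere of $\ell^2(\Gamma)$ defined by $\sqrt\rho$. When $X$ is compact, the total energy can be made arbitrarily small exactly when $\Gamma$ is amenable (cf.\ \cite{Bro81}).

\begin{thmx}\label{main}
Assume that $K_{\oX}+D$ is pseudo-effective. Then for every ample class $A$ and every $\varepsilon>0$ there are a proper closed analytic subset $Z\subset X$, a $\Gamma$-partition of unity $\rho$ over $X\setminus Z$, and a closed positive current
\[
\Theta\in\frac{\pi n}{n+1}\,c_1(K_{\oX}+D)+\varepsilon A,
\]
smooth on $X\setminus Z$, such that $e(\rho)\le\Theta$ on $X\setminus Z$. For no $n$ can the constant $\frac{\pi n}{n+1}$ be lowered.
\end{thmx}

For a K\"ahler metric $\omega$ on $X$, let $\lambda_0(Y,\omega)$ be the infimum of $\int_Y|\nabla f|^2/\int_Yf^2$ over non-zero Lipschitz functions with compact support.

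\begin{corx}\label{cor:spectrum}
Assume that $K_{\oX}+D$ is pseudo-effective. Let $\omega$ be a K\"ahler metric on $X$ which is the restriction of a closed positive current on $\oX$ with nef class $\{\omega\}$. Then
\[
\lambda_0(Y,\omega)\int_X\omega^n\ \le\ \frac{\pi n^2}{n+1}\,(K_{\oX}+D)\cdot\{\omega\}^{n-1}.
\]
In particular, every K\"ahler metric on a non-uniruled projective manifold satisfies
\[
\frac1{\operatorname{Vol}(X)}\int_X\operatorname{Scal}_\omega\,dV\ \le\ -4\Big(1+\frac1n\Big)\lambda_0(Y,\omega).
\]
Equality holds for the Bergman metric and the universal covering of a smooth ball quotient which is compact or has a smooth toroidal compactification.
\end{corx}

Let us compare this with earlier results. If $D=0$, $K_X$ is ample and $\omega$ is K\"ahler--Einstein, Corollary~\ref{cor:spectrum} follows from Munteanu's sharp estimate \cite{Mun09}, which assumes a lower bound on the Ricci curvature. Still for $D=0$ and $K_X$ ample, the K\"ahler--Einstein metric and Bishop's inequality give Theorem~\ref{main} with a constant that grows with $n$. In Riemannian geometry, sharp bounds for $\lambda_0$ in terms of the \emph{minimum} of the scalar curvature are known under spin and index-theoretic hypotheses \cite{Dav03,WZ24}. Corollary~\ref{cor:spectrum} involves only the average of the scalar curvature. It needs no pointwise curvature bound, and no canonical metric enters its proof.

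\subsection{A Milnor--Wood inequality for all groups}
For $\kappa\in H^2(\Gamma,\bR)$, let $\|\kappa\|\in[0,\infty]$ be the infimum of the sup norms of its cocycles \cite{Gro82}, and let $\kappa_X\in H^2(X,\bR)$ be the induced class. The norm is finite, for instance, for Euler classes of actions on the circle, for Toledo classes, and for every class of a word hyperbolic group.

\begin{thmx}\label{thm:MW}
Let $X$ be a non-uniruled projective manifold and suppose that $\|\kappa\|<\infty$. Then
\[
|\kappa_X\cdot C|\le 6\,\|\kappa\|\;K_X\cdot C
\]
for the general member $C$ of every covering family of irreducible curves on $X$.
\end{thmx}

The constant cannot be taken below $2$, since a curve of genus $g\geq2$ has simplicial volume $2(2g-2)$. Our point is that it does not depend on $n$ or $\Gamma$. This gives an effective analogue of \cite[Theorem A(i)]{CDY}, in which a bounded class replaces the linear representation.

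\begin{corx}\label{cor:volume}
Let $X$ be a projective manifold. Suppose that a big class $L\in N^1(X)_\bR$ equals $\kappa_X$, with $\|\kappa\|<\infty$. Let $V$ be a resolution of an $m$-dimensional subvariety not contained in the augmented base locus of $L$, with $m>0$. Then $6\|\kappa\|K_V-L|_V$ is pseudo-effective. In particular $V$ is of general type, and
\[
\vol(K_V)\ \ge\ (6\|\kappa\|)^{-m}\vol(L|_V).
\]
\end{corx}

The qualitative conclusion belongs to the theory of K\"ahler hyperbolic manifolds \cite{Gro91} and its extension to big classes \cite{BDET}. The contribution here is the universal constant.

\subsection{The slope inequality}
All of the above follows from one inequality, which holds with no assumption on $(\oX,D)$.

\begin{dfn}\label{def:dom}
A closed set $Z\subset\oX$ containing $D$ is \emph{negligible} if $Z\cap X$ is a proper analytic subset of $X$, and if there is a quasi-psh function $\psi\le-1$ on $\oX$ which is smooth off $Z$ and tends to $-\infty$ along $Z$.

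We denote by $\cC\subset N^1(\oX)_\bR$ the set of classes containing a closed positive current $\Theta$ with the following property: off some negligible set, $\Theta$ is smooth and $\Theta\ge e(\rho)$ for some $\Gamma$-partition of unity $\rho$.
\end{dfn}

\begin{thmx}\label{thm:slope}
Assume that $\Gamma$ is infinite. Let $\alpha\ne0$ be a movable class on $\oX$. Let $\mu_1\ge\dots\ge\mu_n$ be the Harder--Narasimhan slopes of $\Omega^1_{\oX}(\log D)$ with respect to $\alpha$, repeated according to rank. Then there is an integer $d$ with $1\le d\le n$ such that
\[
\inf_{\theta\in\cC}\ \theta\cdot\alpha\ \le\ \frac{\pi d}{d+1}\,(\mu_1+\dots+\mu_d).
\]
\end{thmx}

Here is the idea. Fix one Hilbert space $H$ of square integrable holomorphic sections on $Y$. Each point $y\in Y$ filters $H$ by the order of vanishing, and a function $\chi$ of this order defines a finite rank operator $T(y)$. The infinitesimal Pl\"ucker formula expresses the energy of $y\mapsto T(y)$ through the Chern forms of sheaves of jets. At large orders the auxiliary line bundle disappears from the estimate. The best choice of $\chi$ is then given by Hardy's inequality, and this produces the constant of the ball.

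Several ingredients are classical. Square integrable sections on coverings were brought into the subject by Gromov \cite{Gro91} and Koll\'ar \cite{Kol95}. Holomorphic maps to projective spaces serve as test functions for eigenvalues in \cite{BLY}. Almost invariant Hilbert--Schmidt operators are Bekka's way of expressing amenability \cite{Bek90}. Maps to the sphere of $\ell^2(\Gamma)$ come from \cite{BCG}, and \S\ref{sec:MW} is a form of Gromov's smoothing inequality \cite{Gro82}. The announced results \cite{OAI,JL,GHX} are not used.

\subsection{Structure of the paper}
In \S\ref{sec:pre} we collect the results that we quote. In \S\ref{sec:jets} we show that the jets of $H$ generate algebraic sheaves, and we bound their degrees. Theorems~\ref{thm:slope} and~\ref{main} are proved in \S\ref{sec:proof}, Corollary~\ref{cor:spectrum} in \S\ref{sec:spectrum}, and Theorem~\ref{thm:MW} and Corollary~\ref{cor:volume} in \S\ref{sec:MW}.

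\subsection*{Convention and notation}
\begin{itemize}
\item We write $\Omega=\Omega^1_{\oX}(\log D)$ and $\bN=\{0,1,2,\dots\}$.
\item A class $\alpha\in N_1(\oX)_\bR$ is \emph{movable} if it is non-negative on all effective divisors. Degrees and slopes are taken with respect to $\alpha$.
\item If $e^{-\varphi}$ is a metric on a line bundle, then $\frac{i}{2\pi}\partial\db\varphi$ represents its first Chern class.
\item The volume form of $\omega$ is $\omega^n/n!$. For real $f$ we have $|\nabla f|^2\omega^n=2n\,i\partial f\wedge\db f\wedge\omega^{n-1}$.
\item The norm $\|T\|$ of a finite rank operator is its Hilbert--Schmidt norm.
\end{itemize}

\section{Preliminaries and notation}\label{sec:pre}

\subsection{Slopes and currents}
We use the following results.

\begin{thm}[\cite{GKP}]\label{thm:GKP}
Let $\alpha$ be a real movable class on a projective manifold. Every torsion-free sheaf has a Harder--Narasimhan filtration with respect to $\alpha$. Reflexive tensor products of semistable sheaves are semistable, and hence so are their reflexive symmetric powers.
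\end{thm}

\begin{thm}[\cite{CP19}]\label{thm:CP}
If $K_{\oX}+D$ is pseudo-effective, then every torsion-free quotient of $\Omega$ has non-negative degree on every movable class.
\end{thm}

\begin{thm}[\cite{BDPP}]\label{thm:BDPP}
A real divisor class on a projective manifold is pseudo-effective if and only if it is non-negative on the general member of every covering family of irreducible curves. The canonical class is pseudo-effective if and only if the manifold is not uniruled.
\end{thm}

We also use the mass bound for non-pluripolar products \cite[\S1]{BEGZ}. Let $\Theta$ and $\omega$ be closed positive $(1,1)$-currents on $\oX$, smooth off a closed pluripolar set $Z$, and suppose that $\{\omega\}$ is nef. Then
\begin{equation}\label{eq:mass}
\int_{\oX\setminus Z}\Theta\wedge\omega^{n-1}\le\{\Theta\}\cdot\{\omega\}^{n-1}.
\end{equation}

\subsection{Two elementary lemmas}

\begin{lem}\label{lem:convex}
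The set $\cC$ is convex, and it is stable under addition of big classes.
\end{lem}

\begin{proof}
A finite union of negligible sets is negligible, and so is every proper algebraic subset containing $D$. The function $(v,t)\mapsto|v|^2/t$ is convex, so $e(\rho)$ is convex in $\rho$. This gives the first assertion. A big class is the sum of a K\"ahler class and the class of an effective $\bR$-divisor, which gives the second.
\end{proof}

\begin{lem}\label{lem:extension}
Let $U$ be a polydisc, $E\subset U$ a divisor, and $g\not\equiv0$ a meromorphic function on $U\setminus E$. Suppose that $\log|g|^2=\varphi_1-\varphi_2$, where $\varphi_1,\varphi_2\not\equiv-\infty$ are psh on $U$. Then $g$ is meromorphic on $U$.
\end{lem}

\begin{proof}
Let $P$ be the polar divisor of $g$. Comparing generic Lelong numbers along its components gives $[P]\le\frac i{2\pi}\partial\db\varphi_2$ on $U\setminus E$. So $P$ has locally finite volume near $E$, and its closure is a divisor by Bishop's theorem. After shrinking $U$ around a given point, there is therefore a holomorphic function $h\not\equiv0$ such that $gh$ is holomorphic on $U\setminus E$.

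We have $|gh|^{2\delta}\le Ce^{-\delta\varphi_2}$, which is locally integrable for small $\delta>0$ by Skoda's theorem. The mean value inequality gives $|gh|^{2\delta}\le C'\operatorname{dist}(\cdot,E)^{-2\dim U}$ locally. Hence $gh$ has at most poles along $E$.
\end{proof}

\section{Jets of square integrable sections}\label{sec:jets}

In this section $\Gamma$ is infinite.

\subsection{The Hilbert space}
Let $B$ be an ample line bundle on $\oX$ with a smooth metric of positive curvature. Let $H$ be the space of square integrable holomorphic $n$-forms on $Y$ with values in $p^*B$. Its norm does not involve a metric on $Y$, and $\Gamma$ acts on it unitarily. We put $M=K_{\oX}+D+B$ and regard the elements of $H$ as sections of $p^*M$.

\begin{lem}\label{lem:infinite}
If $B$ is sufficiently positive, then $\dim H=\infty$.
\end{lem}

\begin{proof}
The manifold $Y$ carries a complete K\"ahler metric, because $X$ does. Choose a small coordinate ball centred at a point $y\in Y$ and a cut-off function $\xi$ supported in it, equal to $1$ near $y$. After replacing $B$ by a power, its curvature plus $i\partial\db(n\xi\log|z|^2)$ dominates the pull-back of a K\"ahler form on $\oX$. The $L^2$ estimate for $(n,1)$-forms \cite{Dem82} then gives an element of $H$ which does not vanish at $y$.

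Suppose that $H$ had a finite orthonormal basis $(s_l)$. The measure $\sum|s_l|^2$ would be $\Gamma$-invariant, non-zero and of finite total mass. This is impossible because $\Gamma$ is infinite.
\end{proof}

We fix such a $B$. Let $J^j$ be the bundle of logarithmic $j$-jets of sections of $M$. In a chart where $D=\{z_1\cdots z_l=0\}$, put $\delta_i=z_i\partial/\partial z_i$ for $i\le l$ and $\delta_i=\partial/\partial z_i$ for $i>l$. Once $M$ is trivialized, $J^j$ is trivialized by $s\mapsto(\delta^as)_{|a|\le j}$. There are exact sequences
\[
0\to \operatorname{Sym}^j\Omega\otimes M\to J^j\to J^{j-1}\to0,\qquad J^{-1}=0 .
\]
Taking jets at $y\in Y$ defines a linear map
\[
R_j(y):H\to J^j_{p(y)},
\]
which depends holomorphically on $y$ and satisfies $R_j(\gamma y)=R_j(y)\circ\gamma^{-1}$.

\begin{lem}\label{lem:bounded}
For any Hermitian metric on $J^j$, the norm of $R_j(y)$ is bounded on $Y$.
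\end{lem}

\begin{proof}
Let $x=p(y)$ lie in a compact part of a chart as above. Use the coordinates $w_i=\log z_i$ for $i\le l$ and $w_i=z_i$ for $i>l$. Around $x$ there is a $w$-polydisc of fixed radius which embeds in $X$. It is simply connected, so it lifts injectively to $Y$.

On this lift write $s=g\,dw_1\wedge\dots\wedge dw_n\otimes b$, where $b$ is a frame of $B$. Then $g$ is the coefficient of $s$ in a frame of $M$, and its Euclidean $L^2$ norm is at most $C\|s\|$. Since $\delta_i=\partial/\partial w_i$, the lemma follows from Cauchy's estimates.
\end{proof}

\subsection{Algebraicity of the jets}
Let $r_j$ be the generic rank of $R_j$, and put $r_{-1}=0$. At a very general point all these ranks are attained. A section with all jets zero at this point vanishes identically. So Lemma~\ref{lem:infinite} gives
\begin{equation}\label{eq:infty}
r_j\longrightarrow\infty .
\end{equation}

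\begin{proposition}\label{prop:algebraic}
There is a saturated algebraic subsheaf $\cJ_j\subset J^j$ of rank $r_j$ whose fibre at $p(y)$ is the image of $R_j(y)$ for general $y$.

Let $\Sigma_j$ be the set, of codimension at least two, where $\cJ_j$ is not a subbundle. Over $X\setminus\Sigma_j$, regard $R_j$ as a map $H\to\bC^{r_j}$ by means of a local frame of $\cJ_j$. Then the local functions
\[
\varphi_j=\log\det(R_jR_j^*)
\]
extend to a psh weight on $\det\cJ_j$ over $\oX$.
\end{proposition}

\begin{proof}
Trivialize $J^j$ over a small polydisc $U\subset\oX$. For a set $I$ of $r_j$ coordinates, let $R_I:H\to\bC^{r_j}$ be the corresponding part of $R_j$, and put $\Phi_I=\det(R_IR_I^*)$. This function is $\Gamma$-invariant, so it is defined on $U\setminus D$. By the Cauchy--Binet formula it is the sum of the squared moduli of the maximal minors of $R_I$ in an orthonormal basis of $H$. Thus $\log\Phi_I$ is psh or identically $-\infty$. It is bounded above by Lemma~\ref{lem:bounded}, so it extends to $U$.

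The image of $R_j$ defines a $\Gamma$-invariant meromorphic section of a Grassmann bundle over $Y$, and hence one over $X$. The ratio $g$ of two of its non-zero Pl\"ucker coordinates, with indices $I$ and $I'$, satisfies $|g|^2=\Phi_I/\Phi_{I'}$. By Lemma~\ref{lem:extension}, the section is meromorphic on $\oX$. It is therefore rational, and it defines $\cJ_j$.

Over $X\setminus\Sigma_j$, the map $R_j$ takes values in $\cJ_j$ by continuity. As above, $\varphi_j$ is psh there, and it is locally bounded above near $D\setminus\Sigma_j$. It transforms as a weight on $\det\cJ_j$. So it extends first across $D\setminus\Sigma_j$, and then across $\Sigma_j$.
\end{proof}

We write $\Theta_j=\frac i{2\pi}\partial\db\varphi_j$. This is a closed positive current in $c_1(\cJ_j)$.

\subsection{The degree of the jet sheaves}
We keep the notation of Theorem~\ref{thm:slope}.

\begin{proposition}\label{prop:degree}
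There are integers $\nu\ge1$ and $1\le d\le n$ such that, as $j\to\infty$,
\[
r_j-r_{j-1}=(\nu+o(1))\frac{j^{d-1}}{(d-1)!},\qquad
\deg\cJ_j\le\nu\,(\mu_1+\dots+\mu_d)\frac{j^{d+1}}{(d+1)!}+O(j^d).
\]
\end{proposition}

\begin{proof}
Let $\cG_i\subset\operatorname{Sym}^i\Omega\otimes M$ be the kernel of $\cJ_i\to\cJ_{i-1}$. This map is generically surjective and $\alpha$ is movable, so
\begin{equation}\label{eq:sum}
\deg\cJ_j\le\sum_{i\le j}\deg\cG_i .
\end{equation}

Fix a very general point $y\in Y$. Choose coordinates $z_1,\dots,z_n$ centred at $y$ such that each step of the Harder--Narasimhan filtration of $\Omega$ is spanned at $y$ by an initial segment of $dz_1,\dots,dz_n$. Trivialize $M$ near $y$. The fibre of $\cG_i$ is then the space $G_i$ of degree $i$ Taylor terms of those $s\in H$ which vanish to order at least $i$ at $y$.

\medskip\noindent\emph{Step 1. The spaces $G_i$ are stable under differentiation.}
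Let $s\in H$ vanish to order at least $i\ge1$ at $y$, with degree $i$ term $g$, and let $v\in\bC^n$. The map $R_{i-1}$ has constant rank near $y$, so its kernel is a holomorphic subbundle of the trivial bundle with fibre $H$. Hence there is a holomorphic family $s_t\in H$, with $s_0=s$, such that $s_t$ vanishes to order at least $i$ at $tv$. Write
\[
s_t(z)=\sum_{|a|\ge i}c_a(t)(z-tv)^a .
\]
Its derivative at $t=0$ is an element of $H$ equal to $-\partial_vg+O(|z|^i)$. Thus $\partial_vG_i\subset G_{i-1}$.

\medskip\noindent\emph{Step 2. Reduction to monomials.}
Give $a\in\bN^n$ the weight $\mu\cdot a=\sum\mu_ka_k$. Order $\bN^n$ first by weight and then lexicographically. This order is invariant under translation. Let $\Lambda\subset\bN^n$ be the set of smallest exponents of the non-zero elements of the spaces $G_i$. Then
\begin{equation}\label{eq:count}
r_i-r_{i-1}=\#\{a\in\Lambda:|a|=i\}.
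\end{equation}
If $a$ is the smallest exponent of $g$ and $a_k>0$, then the smallest exponent of $\partial g/\partial z_k$ is obtained by lowering $a_k$ by one. By Step~1, the monomials with exponent outside $\Lambda$ therefore span an ideal.

The Harder--Narasimhan filtration of $\Omega$ induces, off a set of codimension two, a decreasing filtration of $\operatorname{Sym}^i\Omega$. Its term of index $\lambda$ is spanned at $y$ by the monomials of weight at least $\lambda$. By Theorem~\ref{thm:GKP}, the graded piece of index $\lambda$ is semistable of slope $\lambda$. The induced graded piece of $\cG_i$ has rank $\#\{a\in\Lambda:|a|=i,\ \mu\cdot a=\lambda\}$, and slope at most $\lambda+\deg M$. With \eqref{eq:sum} we obtain
\begin{equation}\label{eq:weights}
\deg\cJ_j\le\sum_{a\in\Lambda,\ |a|\le j}(\mu\cdot a+\deg M).
\end{equation}

\medskip\noindent\emph{Step 3. Counting.}
The complement of a monomial ideal is a finite disjoint union of sets $b+\bN^S$, with $b\in\bN^n$ and $S\subset\{1,\dots,n\}$. Indeed, if $N$ exceeds all the exponents of a finite set of generators, then membership of $a$ depends only on the numbers $\min(a_k,N)$. Let $d$ be the largest cardinality of the sets $S$ which occur for $\Lambda$, and let $\nu$ be the number of pieces with $\#S=d$. By \eqref{eq:infty} we have $d\ge1$.

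The first assertion now follows from \eqref{eq:count}. A piece with $\#S=d$ contributes
\[
\Big(\sum_{k\in S}\mu_k\Big)\frac{j^{d+1}}{(d+1)!}+O(j^d)
\]
to the right-hand side of \eqref{eq:weights}, and every other piece contributes $O(j^d)$. Since $\sum_{k\in S}\mu_k\le\mu_1+\dots+\mu_d$, the second assertion follows.
\end{proof}

\section{Proof of Theorems \ref{thm:slope} and \ref{main}}\label{sec:proof}

\subsection{The energy of the osculating flag}
We still assume that $\Gamma$ is infinite. Fix real numbers $a_0,\dots,a_N$. Let $Z$ be the union of $D$, of the sets $\Sigma_j$, and of the images in $X$ of the sets $\{\rk R_j<r_j\}$, for $j\le N+1$.

The set $Z$ is negligible. To see this, subtract a smooth weight from each $\varphi_j$, take the sum, and add a quasi-psh function with logarithmic poles along $D\cup\bigcup\Sigma_j$. Up to a constant, the result has the properties required of $\psi$ in Definition~\ref{def:dom}.

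For $y$ over $\oX\setminus Z$ and $j\le N+1$, let $P_j(y)$ be the orthogonal projection of $H$ onto $(\ker R_j(y))^\perp$. Put $P_{-1}=0$. These projections have rank $r_j$, increase with $j$, and depend smoothly on $y$. Set
\[
T=\sum_{j=0}^Na_jP_j .
\]
Then $T(\gamma y)=\gamma T(y)\gamma^{-1}$, and $\|T\|$ is constant. We assume that $T\ne0$.

\begin{proposition}\label{prop:energy}
There is a $\Gamma$-partition of unity $\rho$ over $\oX\setminus Z$ such that
\[
e(\rho)\le\frac{4\pi}{\|T\|^2}\sum_{j=0}^Na_j^2\,\Theta_j .
\]
In particular, the class $4\pi\|T\|^{-2}\sum a_j^2\,c_1(\cJ_j)$ belongs to $\cC$.
\end{proposition}

\begin{proof}
Let $F\subset Y$ be a measurable fundamental domain. We regard $H$ as a subspace of the space of all square integrable sections, on which multiplication by $1_F$ is defined. Put
\[
\rho(y)=\frac{\|1_F\,T(y)\|^2}{\|T\|^2}.
\]
Then $\rho(\gamma^{-1}y)=\|1_{\gamma F}T(y)\|^2/\|T\|^2$. These numbers add up to $1$. As an element of $\ell^1(\Gamma)$ they depend smoothly on $y$, because they form a bounded quadratic function of $T(y)$.

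It suffices to prove the inequality after pull-back to a small holomorphic disc, with coordinate $z=u+iv$.

\begin{claim}\label{claim:plucker}
We have $\|\partial_zP_j\|^2=\partial_z\partial_{\bar z}\varphi_j$. The operators $\partial_zP_0,\dots,\partial_zP_N$ are pairwise orthogonal.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:plucker}]
In a frame of $\cJ_j$, the map $R=R_j:H\to\bC^{r_j}$ is holomorphic and surjective, and $P_j=R^*(RR^*)^{-1}R$. Write $R'=\partial_zR$. Since $\partial_zR^*=0$, differentiation gives
\[
\partial_zP_j=R^*(RR^*)^{-1}R'(1-P_j),\qquad
\partial_z\partial_{\bar z}\log\det(RR^*)=\tr\big((RR^*)^{-1}R'(1-P_j)R'^*\big).
\]
The first assertion follows.

If $s$ has zero $(j+1)$-jet at a point, then the derivative of its $j$-jet vanishes there, so $R's=0$. Hence $R'(1-P_{j+1})=0$, and
\[
\partial_zP_j=(\partial_zP_j)(P_{j+1}-P_j).
\]
The projections $P_{j+1}-P_j$ have mutually orthogonal ranges, which gives the second assertion.
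\end{proof}

By the Cauchy--Schwarz inequality, $(\partial_u\rho)^2\le4\rho\,\|1_F\partial_uT\|^2/\|T\|^2$, and likewise for $v$. We sum over the translates of $F$. Since $T$ is self-adjoint, we find
\[
e(\rho)\le\frac{\|\partial_uT\|^2+\|\partial_vT\|^2}{\|T\|^2}\,du\wedge dv
=\frac{2\|\partial_zT\|^2}{\|T\|^2}\,i\,dz\wedge d\bar z .
\]
By Claim~\ref{claim:plucker}, $\|\partial_zT\|^2\,i\,dz\wedge d\bar z=2\pi\sum a_j^2\Theta_j$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:slope}}
Let $\nu$ and $d$ be as in Proposition~\ref{prop:degree}, and put $m=\mu_1+\dots+\mu_d$. Let $\chi\ne0$ be a smooth real function with compact support in $(0,\infty)$. For a large integer $k$, take
\[
a_j=\chi\Big(\frac jk\Big)-\chi\Big(\frac{j+1}k\Big),
\qquad\text{so that}\qquad
T=\sum_{j\ge0}\chi\Big(\frac jk\Big)(P_j-P_{j-1}).
\]
Only finitely many $a_j$ are non-zero. Proposition~\ref{prop:degree} and convergence of Riemann sums give
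\begin{align*}
\|T\|^2&=\frac{\nu\,k^d}{(d-1)!}\int_0^\infty\chi^2\,t^{d-1}dt+o(k^d),\\
\sum_ja_j^2\deg\cJ_j&\le\frac{\nu\,m\,k^d}{(d+1)!}\int_0^\infty\chi'^2\,t^{d+1}dt+o(k^d).
\end{align*}
We apply Proposition~\ref{prop:energy} and let $k\to\infty$. This yields
\[
\inf_{\theta\in\cC}\theta\cdot\alpha\ \le\ \frac{4\pi m}{d(d+1)}\cdot
\frac{\int\chi'^2\,t^{d+1}dt}{\int\chi^2\,t^{d-1}dt}.
\]
Now take $\chi(t)=t^{-d/2}g(\delta\log t)$, where $g\ne0$ is a smooth real function with compact support on $\bR$ and $\delta>0$. The last quotient equals
\[
\frac{d^2}4+\delta^2\,\frac{\int g'^2}{\int g^2}.
\]
Letting $\delta\to0$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{main}}
Put $\theta_0=\frac{\pi n}{n+1}c_1(K_{\oX}+D)$. We prove the slightly more precise statement
\begin{equation}\label{eq:inC}
\theta_0+\varepsilon A\in\cC .
\end{equation}
If $\Gamma$ is finite, a constant $\rho$ shows that $0\in\cC$, and \eqref{eq:inC} follows from Lemma~\ref{lem:convex}.

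Let $\Gamma$ be infinite. The set $\cC$ is convex, and it is non-empty by Proposition~\ref{prop:energy}. Suppose that $\theta_0$ is not in its closure. Then some $\alpha\in N_1(\oX)_\bR$ satisfies
\[
\theta_0\cdot\alpha<\inf_{\theta\in\cC}\theta\cdot\alpha .
\]
Since $\cC$ is stable under addition of big classes, $\alpha$ is non-negative on them, so it is movable. By Theorem~\ref{thm:CP} all the slopes $\mu_i$ are non-negative. Hence, for every $d\le n$,
\[
\frac{\pi d}{d+1}(\mu_1+\dots+\mu_d)\le\frac{\pi n}{n+1}(\mu_1+\dots+\mu_n)=\theta_0\cdot\alpha .
\]
This contradicts Theorem~\ref{thm:slope}.

So there is $\theta\in\cC$ close enough to $\theta_0$ that $\theta_0+\varepsilon A-\theta$ is ample. Lemma~\ref{lem:convex} gives \eqref{eq:inC}. The optimality of the constant is proved in Remark~\ref{rem:sharp}. \qed

\section{The bottom of the spectrum}\label{sec:spectrum}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
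Let $Z$, $\psi$, $\rho$ and $\Theta$ be given by \eqref{eq:inC} and Definition~\ref{def:dom}.

\medskip\noindent\emph{Step 1. Cut-off functions.}
Choose a K\"ahler form $\omega_0$ on $\oX$ with $i\partial\db\psi\ge-\omega_0$. Since $\psi\le-1$, the current $S=\omega_0-i\partial\db\log(-\psi)$ is closed and positive, and
\[
S\ge\psi^{-2}\,i\partial\psi\wedge\db\psi\qquad\text{off }Z .
\]
Let $\xi$ be a smooth decreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\xi_k=\xi(k^{-1}\log(-\psi))$. These functions have compact support in $\oX\setminus Z$ and increase to $1$ there. They satisfy $i\partial\xi_k\wedge\db\xi_k\le Ck^{-2}S$. By \eqref{eq:mass},
\[
\int_X|\nabla\xi_k|^2\,\omega^n\longrightarrow0 .
\]

\medskip\noindent\emph{Step 2. The test functions.}
The function $f_k=(\xi_k\circ p)\sqrt\rho$ is locally Lipschitz on $Y$. Using $\sum_\gamma\gamma^*\rho=1$ and $\sum_\gamma\gamma^*d\rho=0$, we get
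\[
\int_Yf_k^2\,\omega^n=\int_X\xi_k^2\,\omega^n,\qquad
\int_Y|\nabla f_k|^2\omega^n=n\int_X\xi_k^2\,e(\rho)\wedge\omega^{n-1}+\int_X|\nabla\xi_k|^2\omega^n .
\]
The support of $f_k$ lies over a compact subset of $X$, where $\omega$ is comparable to a complete metric. So $f_k$ is a limit in $W^{1,2}$ of Lipschitz functions with compact support, and it may be used as a test function for $\lambda_0$. Letting $k\to\infty$ and using $e(\rho)\le\Theta$ and \eqref{eq:mass}, we find
\[
\lambda_0(Y,\omega)\int_X\omega^n\le n\,(\theta_0+\varepsilon A)\cdot\{\omega\}^{n-1}.
\]
The first inequality follows as $\varepsilon\to0$. The second follows from Theorem~\ref{thm:BDPP} and the identity
\[
\int_X\operatorname{Scal}_\omega\,\omega^n=-4\pi n\,K_X\cdot\{\omega\}^{n-1}.
\]

\medskip\noindent\emph{Step 3. Ball quotients.}
Normalize the Bergman metric $\omega$ to have holomorphic sectional curvature $-4$. The ball then has $\lambda_0=n^2$ and Ricci form $-2(n+1)\omega$. So $c_1(K_{\oX}+D)=\frac{n+1}\pi\{\omega\}$. In the non-compact case, $\omega$ extends to a closed positive current with this nef class and $\int_X\omega^n=\{\omega\}^n$, by Mumford \cite{Mum77}. Both sides of the first inequality are therefore equal to $n^2\int_X\omega^n$.
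\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that Theorem~\ref{main} held with a constant $c$ for a compact ball quotient of dimension $n$. Here $Z$ is algebraic, hence negligible. Steps 1--3 would give $n^2\le nc\,\frac{n+1}\pi$, that is, $c\ge\frac{\pi n}{n+1}$. Compact ball quotients exist in every dimension, so the constant is optimal.
\end{rem}

\section{Bounded classes and subvarieties}\label{sec:MW}

\begin{lem}\label{lem:whitney}
Let $C$ be a compact Riemann surface with a principal $\Gamma$-covering, not necessarily connected. Let $\rho$ be a $\Gamma$-partition of unity over the complement of a finite set. If $\kappa\in H^2(\Gamma,\bR)$ has finite norm, then
\[
|\kappa_C\cdot[C]|\le\frac4{\sqrt6}\,\|\kappa\|\int_Ce(\rho).
\]
\end{lem}

\begin{proof}
\emph{Step 1. We may assume that $\rho$ is defined over all of $C$.}
Let $\rho_0$ be a $\Gamma$-partition of unity over $C$ with compact support. Let $\vartheta$ be a smooth function which equals $\pi/2$ near the finite set and vanishes outside a small neighbourhood of it. Then $\rho'=\cos^2\vartheta\,\rho+\sin^2\vartheta\,\rho_0$ is a $\Gamma$-partition of unity over $C$. The function $(v,t)\mapsto|v|^2/t$ is subadditive, so
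\[
e(\rho')\le\cos^2\vartheta\,e(\rho)+\sin^2\vartheta\,e(\rho_0)+2i\,\partial\vartheta\wedge\db\vartheta .
\]
A finite set has zero capacity. We can therefore choose $\vartheta$ so that the last two terms have arbitrarily small integral.

\medskip\noindent\emph{Step 2. A form representing $\kappa_C$.}
Let $c:\Gamma^3\to\bR$ be a bounded invariant cocycle representing $\kappa$. Alternation does not increase the norm, so we may take $c$ alternating. We extend it to a trilinear form on $\ell^1(\Gamma)$. On the affine space of all $\xi\in\ell^1(\Gamma)$ with sum $1$, consider the two-form
\[
\Xi(\eta,\eta')=2\,c(\xi,\eta,\eta').
\]
By the cocycle identity it does not depend on $\xi$, so it is closed. It is $\Gamma$-invariant, and its integral over the triangle with vertices $\delta_{\gamma_0},\delta_{\gamma_1},\delta_{\gamma_2}$ is $c(\gamma_0,\gamma_1,\gamma_2)$.

Any two equivariant maps to this affine space are equivariantly homotopic along straight lines. Hence the pull-back of $\Xi$ by $\xi(y)=(\rho(\gamma^{-1}y))_\gamma$ represents $\kappa_C$.

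\medskip\noindent\emph{Step 3. The pointwise bound.}
Let $z=u+iv$ be a local coordinate. At a given point, regard $\xi$ as a probability measure on $\Gamma$, with expectation $\mathbb E$. The derivatives of $\xi$ vanish at every $\gamma$ where $\xi$ does, so we may write $\partial_u\xi=a\xi$ and $\partial_v\xi=b\xi$. Then
\[
e(\rho)=\tfrac14\big(\mathbb Ea^2+\mathbb Eb^2\big)\,du\wedge dv .
\]
Take three independent samples $\gamma_0,\gamma_1,\gamma_2$, and let $\Delta$ be the determinant with rows $(1,a(\gamma_i),b(\gamma_i))$. Since $c$ is alternating, $c(\xi,\partial_u\xi,\partial_v\xi)=\frac16\mathbb E[c\,\Delta]$. By the Cauchy--Binet formula, $\mathbb E\Delta^2$ is $6$ times the Gram determinant of $1,a,b$. It is therefore at most $6\,\mathbb Ea^2\,\mathbb Eb^2$. We conclude that
\[
|\Xi(\partial_u\xi,\partial_v\xi)|\le\frac{\sqrt6}3\,\|c\|_\infty\sqrt{\mathbb Ea^2\,\mathbb Eb^2}
\le\frac{\|c\|_\infty}{\sqrt6}\big(\mathbb Ea^2+\mathbb Eb^2\big).
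\]
Integrating over $C$ and taking the infimum over $c$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MW}]
By Theorem~\ref{thm:BDPP}, $K_X$ is pseudo-effective. Let $Z$, $\rho$ and $\Theta$ be given by Theorem~\ref{main}. A general member $C$ of the family is not contained in $Z$, and its homology class does not depend on the member chosen. On its normalization, the pull-back of $\rho$ has total energy at most $\{\Theta\}\cdot C$. Lemma~\ref{lem:whitney} gives
\[
|\kappa_X\cdot C|\le\frac4{\sqrt6}\,\|\kappa\|\Big(\frac{\pi n}{n+1}K_X\cdot C+\varepsilon A\cdot C\Big).
\]
It remains to let $\varepsilon\to0$ and to note that $4\pi/\sqrt6<6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
The class $L|_V$ is big. It comes from the group $\Gamma$, so it has degree zero on every rational curve. Hence $V$ is not uniruled.

Restricting $\kappa$ to the image of $\pi_1(V)$ does not increase its norm. By Theorems~\ref{thm:MW} and~\ref{thm:BDPP}, the class $6\|\kappa\|K_V-L|_V$ is pseudo-effective. In particular $\|\kappa\|>0$ and $K_V$ is big. The volume bound follows, because adding a pseudo-effective class does not decrease the volume.
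\end{proof}

\end{document}
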